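# A positive formula and a polynomial-time positivity test for Kronecker coefficients with one partition of bounded length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every Kronecker coefficient $g(\lambda,\mu,\nu)$, multiplied by a product of hook lengths, is the squared norm of an explicit derivative of one $n\times n$ determinant. Suppose that one of the three partitions has a bounded number of rows and the other two are arbitrary. Then the identity gives a subtraction-free formula for $g$ whose terms and normalizing factor are computable in polynomial time. It also decides whether $g>0$ in randomized polynomial time. With no bound on the number of rows, this decision problem is NP-hard. We prove the same results for reduced Kronecker coefficients and for two families of plethysm coefficients.

## 1. Introduction

For $\lambda,\mu,\nu\vdash n$, the Kronecker coefficient is
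$$g(\lambda,\mu,\nu)=\dim\,(S^\lambda\otimes S^\mu\otimes S^\nu)^{S_n},$$
where $S^\lambda$ is the Specht module. Two central problems are to find a positive formula for $g$ [Sta, Problem 10] and to decide efficiently whether $g>0$ [Mu1]. Throughout, partitions are given in unary, so "polynomial" means polynomial in $n$. We write $\ell(\nu)$ for the number of rows of $\nu$.

### Previous results

*Positive formulas.* We list the results in which two of the partitions may have any number of rows.

- Ballantine and Orellana [BO] treated two-row $\nu$, and Bowman, De Visscher and Orellana [BDO] treated two-row and hook $\nu$. Both assume that certain first rows are long.
- Blasiak [Bl] gave a rule for all hooks.
- A rule for all two-row $\nu$ was given very recently in [2R].

To my knowledge, no positive formula was known for general three-row $\nu$. Fei's polyhedral formulas [Fei] for such $\nu$ are alternating sums.

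*Deciding positivity.* Mulmuley conjectured that this is in P, but Ikenmeyer, Mulmuley and Walter [IMW] proved that it is NP-hard. It lies in the quantum class QMA [BCGHZ] and is not known to lie in NP. Polynomial-time algorithms were known in two main cases:

- all three lengths are bounded [CDW, PP];
- $\dim S^\nu$ is polynomially bounded, which means that $\nu$ is a row or a column up to boundedly many boxes [Pa].

The first case covers two bounded lengths, since $g=0$ if $\ell(\nu)>\ell(\lambda)\ell(\mu)$. The remaining case, with exactly one bounded length, was to my knowledge open even for two rows.

### Results

Let $f^\lambda=\dim S^\lambda$, and let $H_\lambda=n!/f^\lambda$ be the product of the hook lengths. Put $k=\ell(\nu)$. Take matrices of independent variables:

- $T_1,\dots,T_k$, of size $\ell(\lambda)\times\ell(\mu)$;
- $W_1,\dots,W_k$, of size $\lambda_1\times\mu_1$;
- $Z=(z_{pq})$, of size $k\times k$.

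Let $M$ be the $n\times n$ matrix with rows indexed by the cells $(i,j)$ of $\lambda$, columns indexed by the cells $(i',j')$ of $\mu$, and entries
$$M_{(i,j),(i',j')}=\sum_{p,q=1}^k z_{pq}\,T_p(i,i')\,W_q(j,j').$$
Let $\Delta_\nu(Z)$ be the product of the leading principal minors of $Z$ of sizes $\nu'_1,\nu'_2,\dots$, where $\nu'$ is the conjugate partition. Define
$$\Phi(T,W)=\Delta_\nu(\partial/\partial Z)\,\det M .$$
This is an integer polynomial of degree $n$ in $T$ and degree $n$ in $W$. It does not involve $Z$.

For real polynomials, put $(P,Q)=\mathbb E\,[P\overline Q]$, where the variables are independent standard complex Gaussians.

**Theorem A.** *Let $\lambda,\mu,\nu\vdash n$ be arbitrary and let $g=g(\lambda,\mu,\nu)$. There are orthonormal polynomials $F_1,\dots,F_g$ in $T$ and orthonormal polynomials $G_1,\dots,G_g$ in $W$ such that*
$$\Phi(T,W)=\sqrt{H_\lambda H_\mu}\;H_\nu\sum_{l=1}^{g}F_l(T)\,G_l(W).$$
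*In particular,*
$$g(\lambda,\mu,\nu)=\frac{\mathbb E\,|\Phi(T,W)|^2}{H_\lambda H_\mu H_\nu^2}. \tag{1}$$

The cost of evaluating $\Phi$ is exponential only in $k^2$, and the expectation can be replaced exactly by a finite sum. To state the consequences, we call an identity
$$r=\frac1D\sum_y h(y)$$
a *positive formula* for $r$ if $y$ runs over strings of polynomial length, every $h(y)$ is a nonnegative integer, and $D$ is a positive integer computable in polynomial time. Its *cost* is the time needed to compute one term $h(y)$.

Polynomial cost implies $D\cdot r\in\#\mathrm P$, and so puts the problem "$r>0$?" in NP. This is a real restriction. By [IPP], the squared characters $\chi^\lambda(\mu)^2$ have no such formula unless the polynomial hierarchy collapses.

**Theorem B.** *Let $\lambda,\mu,\nu\vdash n$ and $k=\ell(\nu)$.*

1. *The coefficient $g=g(\lambda,\mu,\nu)$ has a positive formula of cost $n^{O(k^2)}$. It is formula (4) below, with $P=\Phi$ and $c=H_\lambda H_\mu H_\nu^2$.*
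2. *Given $t\ge1$, a randomized algorithm running in time $n^{O(k^2)}\,\mathrm{poly}(t)$ outputs a nonnegative integer that never exceeds $\min(g,t)$, and equals $\min(g,t)$ with probability at least $1/2$.*

*Thus, for every fixed $k$, an explicit multiple of $g$ is in $\#\mathrm P$, and deciding $g>0$ is in $\mathrm{RP}\subseteq\mathrm{NP}$.*

Since $g$ is symmetric and $g(\lambda,\mu,\nu)=g(\lambda,\mu',\nu')$, it suffices that any one of the partitions has boundedly many rows or boundedly many columns. Section 5 extends Theorem B to reduced Kronecker coefficients and shows that the restriction on $k$ is close to optimal.

The method also applies to plethysm [Sta, Problem 9]. For an arbitrary inner partition $\mu$, the Carré–Leclerc rule [CL] decomposes $s_\nu[s_\mu]$ when $|\nu|=2$. An alternating formula for $s_\nu[s_{(2)}]$ is given in [BP]. Deciding positivity of plethysm coefficients is NP-hard in general [FI].

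**Theorem C.** *Fix $k$. Each of the following families has a positive formula of polynomial cost, and its positivity is decidable in RP:*

1. *$\langle s_\nu[s_\mu],s_\lambda\rangle$ with $|\nu|\le k$ and $\lambda,\mu$ arbitrary;*
2. *$\langle s_\nu[s_{(2)}],s_\lambda\rangle=\langle s_\nu[s_{(1,1)}],s_{\lambda'}\rangle$ with $\ell(\nu)\le k$ and $\lambda$ arbitrary.*

Section 7 gives a weaker result for partitions $\nu$ that have both long rows and long columns.

**What is not proved.** I do not remove the factor $D$, so I do not prove $g\in\#\mathrm P$ for $k\geq 3$. For $k=2$, the rule of [2R] needs no such factor. The positivity test is randomized, and the problem for three arbitrary partitions remains open.

**Sources of the ideas.** The determinant $\det M$ is of the type introduced by Schofield [Sch] for quiver semi-invariants. Derksen and Weyman [DW] proved spanning and reciprocity theorems for such determinants, and Fei [Fei] applied quiver semi-invariants to Kronecker coefficients. The operator $\Delta_\nu(\partial)$ is a form of Cayley's $\Omega$-process, used algorithmically in bounded dimension in [Mu2]. Amanov and Yeliussizov [AY] express $g$ as the rank of a matrix of signed sums that pairs conjugate shapes. Pak and Robichaux [PR] use identity testing for Schubert coefficients.

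The pairing $\Phi$ has two further properties. Its nonzero singular values are all equal and explicit, which turns a rank into a positive sum. Also, it can be evaluated efficiently when only one partition is short.

## 2. Three lemmas

All vector spaces are real and carry standard orthonormal bases. The inner product $\langle\,,\rangle$ is extended bilinearly to vectors with complex or variable entries. We regroup tensor factors freely. Monomials are orthogonal for $(\,,)$, with $(x^a,x^a)=\prod_i a_i!$. Hence $(P,Q)=P(\partial)Q$ for homogeneous $P,Q$ of equal degree.

For $\xi\in U^{\otimes n}$, define a polynomial on $U$ by $p_\xi(x)=\langle\xi,x^{\otimes n}\rangle$.

**Lemma 1.** $(p_\xi,p_\eta)=\sum_{\sigma\in S_n}\langle\xi,\sigma\eta\rangle$.

*Proof.* By bilinearity we may take $\xi,\eta$ to be basis tensors, that is, words. Both sides equal $\prod a_i!$ if the two words have the same content $a$, and are zero otherwise. ∎

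For $\kappa\vdash n$, let $E_\kappa\subset(\mathbb R^{\ell(\kappa)})^{\otimes n}$ be the space of $GL_{\ell(\kappa)}$-highest weight vectors of weight $\kappa$. By Schur–Weyl duality, $E_\kappa$ is a real orthogonal form of $S^\kappa$. In particular, every endomorphism of $E_\kappa$ that commutes with $S_n$ is a scalar.

Order the cells of $\kappa$ lexicographically, and put
$$\omega_\kappa=\sum_{\sigma\in S_n}\operatorname{sgn}(\sigma)\,\sigma\Big(\bigotimes_{(i,j)\in\kappa}(e_i\otimes e_j)\Big)\in(\mathbb R^{\ell(\kappa)})^{\otimes n}\otimes(\mathbb R^{\kappa_1})^{\otimes n}.$$
This is the usual highest weight vector of skew Howe duality.

**Lemma 2.** *There is an isometry $J_\kappa:E_\kappa\to E_{\kappa'}$ with $J_\kappa\sigma=\operatorname{sgn}(\sigma)\,\sigma J_\kappa$ such that*
$$\omega_\kappa=\sqrt{H_\kappa}\,\sum_u u\otimes J_\kappa u,$$
*where $u$ runs over any orthonormal basis of $E_\kappa$.*

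*Proof.* The vector $\omega_\kappa$ has weight $(\kappa,\kappa')$. A simple raising operator of either general linear group moves one cell up or to the left. The new cell already belongs to $\kappa$, so the antisymmetrization vanishes. Hence $\omega_\kappa\in E_\kappa\otimes E_{\kappa'}$.

Write $\omega_\kappa=\sum_u u\otimes Cu$ with $C$ linear. The relation $(\sigma\otimes\sigma)\omega_\kappa=\operatorname{sgn}(\sigma)\omega_\kappa$ says that $\sigma C\sigma^{-1}=\operatorname{sgn}(\sigma)C$. So $C^{\mathsf T}C$ commutes with $S_n$ and is a scalar. Its trace is $\|\omega_\kappa\|^2=n!$, so the scalar is $n!/f^\kappa=H_\kappa$. Take $J_\kappa=C/\sqrt{H_\kappa}$. ∎

Let $V=\mathbb R^{\ell(\nu)}$, and regard $Z$ as an element of $V\otimes V$. Put
$$\delta_\nu=\frac1{f^\nu}\sum_v v\otimes v,$$
where $v$ runs over an orthonormal basis of $E_\nu$. This is a symmetric tensor in $(V\otimes V)^{\otimes n}$.

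**Lemma 3.** $\Delta_\nu(Z)=\langle\delta_\nu,Z^{\otimes n}\rangle$.

*Proof.* Let $\delta$ be the unique symmetric tensor with $p_\delta=\Delta_\nu$. For upper triangular matrices $b,c$,
$$\Delta_\nu(b^{\mathsf T}Zc)=\prod_i(b_{ii}c_{ii})^{\nu_i}\,\Delta_\nu(Z).$$
So $\delta\in E_\nu\otimes E_\nu$. Since $\delta$ is $S_n$-invariant, it is a multiple of $\sum_v v\otimes v$. The multiple is $1/f^\nu$, because $\Delta_\nu(I)=1$ and $\langle v\otimes v,I^{\otimes n}\rangle=\langle v,v\rangle=1$. ∎

## 3. Proof of Theorem A

Put $A=\mathbb R^{\ell(\lambda)}$, $A'=\mathbb R^{\lambda_1}$, $B=\mathbb R^{\ell(\mu)}$ and $B'=\mathbb R^{\mu_1}$. Regard $T$ as an element of $A\otimes B\otimes V$ and $W$ as an element of $A'\otimes B'\otimes V$.

The matrix $M$ is the submatrix of $X=\sum z_{pq}T_p\otimes W_q$ on the cells of $\lambda$ and $\mu$. Expanding $\omega_\lambda$ and $\omega_\mu$ gives
$$n!\det M=\langle\omega_\lambda\otimes\omega_\mu,X^{\otimes n}\rangle
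=\langle\omega_\lambda\otimes\omega_\mu\otimes Z^{\otimes n},\;T^{\otimes n}\otimes W^{\otimes n}\rangle .$$
By Lemmas 1 and 3, for any tensor $\pi\in(V\otimes V)^{\otimes n}$ we have
$$\Delta_\nu(\partial/\partial Z)\,\langle\pi,Z^{\otimes n}\rangle=n!\,\langle\pi,\delta_\nu\rangle. \tag{2}$$
Therefore
$$\Phi=\langle\omega_\lambda\otimes\omega_\mu\otimes\delta_\nu,\;T^{\otimes n}\otimes W^{\otimes n}\rangle .$$

Let $E=E_\lambda\otimes E_\mu\otimes E_\nu\subset(A\otimes B\otimes V)^{\otimes n}$, and let
$$J=J_\lambda\otimes J_\mu\otimes 1:\;E\longrightarrow E_{\lambda'}\otimes E_{\mu'}\otimes E_\nu\subset(A'\otimes B'\otimes V)^{\otimes n}.$$
The map $J$ is an isometry. It commutes with $S_n$, because the two signs cancel. By Lemma 2,
$$\Phi=\frac{\sqrt{H_\lambda H_\mu}}{f^\nu}\sum_\xi p_\xi(T)\,p_{J\xi}(W). \tag{3}$$
Here $\xi$ may run over any orthonormal basis of $E$, since $\sum_\xi\xi\otimes J\xi$ does not depend on that basis.

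Choose a basis that begins with an orthonormal basis $\xi_1,\dots,\xi_g$ of $E^{S_n}$. Every other basis vector has $S_n$-average zero, so its polynomial $p_\xi$ vanishes. The tensors $\xi_l$ and $J\xi_l$ are symmetric. By Lemma 1, the families
$$F_l=p_{\xi_l}/\sqrt{n!},\qquad G_l=p_{J\xi_l}/\sqrt{n!}$$
are orthonormal. Substituting into (3) and using $n!/f^\nu=H_\nu$ gives the expansion in Theorem A. The products $F_l(T)G_l(W)$ are orthonormal, so (1) follows. ∎

*Example.* Take $\lambda=(2)$ and $\mu=\nu=(1,1)$. Then $T$ and $W$ may be viewed as $2\times2$ matrices, and $\det M=\det T\,\det Z\,\det W$. So $\Phi=2\det T\det W$ and $\mathbb E|\Phi|^2=16=H_\lambda H_\mu H_\nu^2$. This gives $g=1$, as expected.

## 4. Finite formulas and algorithms

We replace the Gaussian by a finite rational distribution with the same low moments. The argument goes back to Hausdorff's work on Waring's problem [Ha]. We include the bounds on bit length.

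**Lemma 4.** *In time $\mathrm{poly}(n)$ one can compute integers $x_0,\dots,x_{2n}$ and positive integers $R,w_0,\dots,w_{2n}$ with the following property. Put $w=\sum_jw_j$. The random variable equal to $x_j/R$ with probability $w_j/w$ has the same moments of order at most $2n$ as a standard real Gaussian $\Gamma$.*

*Proof.* Put $m=2n+1$. For distinct real nodes $y=(y_0,\dots,y_{2n})$, set
$$\ell_j(x)=\prod_{i\ne j}\frac{x-y_i}{y_j-y_i},\qquad q_j(y)=\mathbb E\,\ell_j(\Gamma).$$
By Lagrange interpolation, $\mathbb E\,Q(\Gamma)=\sum_jq_j(y)Q(y_j)$ whenever $\deg Q\le2n$. Rational nodes give rational weights. It therefore suffices to find, in polynomial time, rational nodes for which all $q_j$ are positive.

Let $\mathrm{He}_m$ be the monic Hermite polynomial of degree $m$, orthogonal for $\Gamma$ to all polynomials of lower degree. Its coefficients are integers of polynomial bit length. Its roots $\zeta=(\zeta_0,\dots,\zeta_{2n})$ are simple and lie in $[-2\sqrt m,2\sqrt m]$.

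Take $y=\zeta$. Then $\ell_j^2-\ell_j$ is $\mathrm{He}_m$ times a polynomial of degree less than $m$, so $q_j(\zeta)=\mathbb E\,\ell_j(\Gamma)^2$. A monic polynomial of degree $m-1$ has mean square at least $\mathbb E\,\mathrm{He}_{m-1}(\Gamma)^2=(m-1)!$. Hence
$$q_j(\zeta)\ge(4\sqrt m)^{-2m}.$$

The discriminant of $\mathrm{He}_m$ is a positive integer, so the roots are at least $\gamma=(4\sqrt m)^{-m^2}$ apart. Each $q_j(y)$ is a multilinear polynomial with coefficients of absolute value at most $m!$, divided by $\prod_{i\neq j}(y_j-y_i)$. On the box $|y_i-\zeta_i|\le\gamma/4$, its partial derivatives are therefore bounded by $2^{\mathrm{poly}(m)}$.

So all the weights remain positive when the roots are approximated to $\mathrm{poly}(m)$ bits. Bisection with Sturm sequences finds such approximations in polynomial time. Clearing denominators gives $R$, $x_j$ and $w_j$. ∎

For $y\in\{0,\dots,2n\}^{2L}$, put
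$$w(y)=\prod_{j=1}^{2L}w_{y_j},\qquad x(y)=\big(x_{y_{2j-1}}+\sqrt{-1}\,x_{y_{2j}}\big)_{j=1}^L .$$

**Proposition 5.** *Let $P$ be an integer polynomial in $L$ variables, homogeneous of degree $2n$ and of degree at most $n$ in each variable. Suppose that $(P,P)=cr$ for a known positive integer $c$. Suppose also that $P$ can be evaluated at Gaussian integers of $b$ bits in time $\tau\cdot\mathrm{poly}(n,L,b)$.*

*(a) We have*
$$r=\frac{1}{(4R^4)^n\,w^{2L}\,c}\;\sum_{y\in\{0,\dots,2n\}^{2L}}w(y)\,\big|P(x(y))\big|^2. \tag{4}$$
*Each summand is a nonnegative integer computable in time $\tau\cdot\mathrm{poly}(n,L)$.*

*(b) A randomized test running in time $\tau\cdot\mathrm{poly}(n,L)$ always rejects if $r=0$, and accepts with probability at least $1/2$ if $r>0$.*

*(c) Suppose further that $P=\sqrt c\,\sum_{l=1}^rF_l(T)G_l(W)$ with both families orthonormal. Then a randomized algorithm running in time $\tau\cdot\mathrm{poly}(n,L,t)$ outputs a nonnegative integer that is at most $\min(r,t)$, with equality with probability at least $1/2$.*

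*Proof.* (a) As a polynomial in the $2L$ real coordinates, $|P|^2$ is homogeneous of degree $4n$ and has degree at most $2n$ in each coordinate. If these coordinates are independent standard real Gaussians, then each complex variable is $\sqrt2$ times a standard complex Gaussian. The mean of $|P|^2$ is then $4^n(P,P)$. This mean is unchanged when the coordinates are replaced by independent copies of the variable of Lemma 4. Multiplying by $R^{4n}w^{2L}$ gives (4).

(b) We have $r>0$ if and only if $P\ne0$. The Schwartz–Zippel lemma says that a nonzero polynomial of degree $e$ vanishes at a uniformly random point of $\{1,\dots,N\}^L$ with probability at most $e/N$. Evaluate $P$ at one such point, with $N\ge4n$, and accept if the value is nonzero.

(c) Choose random integer points $T^{(1)},\dots,T^{(t)}$ and $W^{(1)},\dots,W^{(t)}$. Output the rank of the $t\times t$ matrix $\big(P(T^{(a)},W^{(b)})\big)_{a,b}$. This matrix factors through $\mathbb R^r$, so its rank is at most $\rho=\min(r,t)$.

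Assume $r>0$. The $F_l$ are linearly independent, so there are $r$ points at which their evaluation matrix is invertible. The same holds for the $G_l$. The corresponding $r\times r$ matrix of values of $P$ is invertible, and so has a nonzero $\rho\times\rho$ minor.

It follows that the leading $\rho\times\rho$ minor of our $t\times t$ matrix is a nonzero polynomial in the coordinates of the points. Its degree is at most $2nt$. Apply the Schwartz–Zippel lemma with $N\ge4nt$. ∎

**Proof of Theorem B.** The polynomial $\Phi$ has $L=k(\ell(\lambda)\ell(\mu)+\lambda_1\mu_1)\le2n^3$ variables.

Fix Gaussian-integer values of $T$ and $W$ with $b$ bits. Then $\det M$ and $\Delta_\nu$ are polynomials of degree $n$ in the $k^2$ variables $z_{pq}$. Evaluate both on the grid $\{0,\dots,n\}^{k^2}$, and recover their coefficients by interpolating one variable at a time. Then compute
$$\Phi(T,W)=\sum_a\Big(\prod_{p,q}a_{pq}!\Big)\,\big([Z^a]\Delta_\nu\big)\,\big([Z^a]\det M\big).$$
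Each determinant takes polynomial time, and all the numbers involved have $\mathrm{poly}(n,b)$ bits. The total time is $(n+1)^{k^2}\mathrm{poly}(n,b)$.

By Theorem A, Proposition 5 applies with $P=\Phi$, $r=g$, $c=H_\lambda H_\mu H_\nu^2$ and $\tau=(n+1)^{k^2}$. ∎

## 5. Reduced coefficients and sharpness

Write $\alpha[n]=(n-|\alpha|,\alpha_1,\alpha_2,\dots)$. The reduced Kronecker coefficient $\bar g(\alpha,\beta,\gamma)$ is the value of $g(\alpha[n],\beta[n],\gamma[n])$ for large $n$. The formulas of [BDO, §5] cover the case where $\gamma$ is one row or one column.

**Corollary 6.** *Fix $k$. For $\ell(\gamma)\le k$ and arbitrary $\alpha,\beta$, the coefficient $\bar g(\alpha,\beta,\gamma)$ has a positive formula of polynomial cost, and its positivity is decidable in RP.*

*Proof.* By Brion's bound (see [BDO, §3.2]), the stable value is attained once the three padded sequences are partitions and $n\ge|\alpha|+|\beta|+\gamma_1$. Take $n=2(|\alpha|+|\beta|+|\gamma|)+2$. Since $\ell(\gamma[n])\le k+1$, Theorem B applies. ∎

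Theorem B also locates the threshold for hardness in terms of the number of rows.

**Corollary 7.** *On triples with $\ell(\nu)\le n^{o(1)}$, positivity of $g$ is decidable in randomized time $\exp(n^{o(1)})$. For every fixed $\varepsilon>0$, it is NP-hard on triples whose lengths are all at most $n^\varepsilon$.*

*Proof.* The first statement follows from Theorem B.

For the second, we reduce from the general problem, which is NP-hard in unary [IMW]. Let $\lambda,\mu,\nu\vdash m$, and let $\dim A=\dim B=m$. Then $g(\lambda,\mu,\nu)$ is the multiplicity of $\mathbb S_\lambda A\otimes\mathbb S_\mu B$ in $\mathbb S_\nu(A\otimes B)$, where $\mathbb S$ denotes the Schur functor. Tensoring with $\det(A\otimes B)^t=(\det A)^{mt}\otimes(\det B)^{mt}$ gives
$$g(\lambda,\mu,\nu)=g\big(\lambda+((mt)^m),\ \mu+((mt)^m),\ \nu+(t^{m^2})\big),$$
where $(a^b)$ is the rectangle with $b$ rows of length $a$. The new partitions have size $n=m+tm^2$ and at most $m^2$ rows. With $t=m^{\lceil2/\varepsilon\rceil}$, the size $n$ is polynomial in $m$ and $m^2\le n^\varepsilon$. ∎

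## 6. Proof of Theorem C

The spaces $A,A',B,B'$ are as in Section 3.

### Outer partition of bounded size

Let $\nu\vdash d$, $\mu\vdash m$ and $\lambda\vdash n=dm$. Put $a=\langle s_\nu[s_\mu],s_\lambda\rangle$. Take $T_1,\dots,T_d\in A\otimes B$ and $W_1,\dots,W_d\in A'\otimes B'$.

Let $N(T;W)$ be the $n\times n$ matrix with rows $(i,j)\in\lambda$, columns $(p,i',j')\in\{1,\dots,d\}\times\mu$, and entries $T_p(i,i')W_p(j,j')$. Define
$$\Psi=\sum_{\pi\in S_d}\chi^\nu(\pi)\,\det N(T_{\pi(1)},\dots,T_{\pi(d)};W).$$

Write $T^{[m]}=T_1^{\otimes m}\otimes\dots\otimes T_d^{\otimes m}$, and define $W^{[m]}$ in the same way. Expanding the antisymmetrizations gives
$$(m!)^d\det N=\langle\omega_\lambda\otimes\omega_\mu^{\otimes d},\;T^{[m]}\otimes W^{[m]}\rangle .$$

Let $E=E_\lambda\otimes E_\mu^{\otimes d}\subset(A\otimes B)^{\otimes n}$, and let $K$ be its space of $(S_m)^d$-invariants. The isometry $J=J_\lambda\otimes J_\mu^{\otimes d}$ commutes with $(S_m)^d$, because the signs cancel.

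Put $\tilde p_\xi(T)=(m!)^{-d/2}\langle\xi,T^{[m]}\rangle$, and likewise for $W$. By Lemma 1, applied to each block, $\xi\mapsto\tilde p_\xi$ is an isometry on $(S_m)^d$-invariant tensors. It vanishes on the orthogonal complement of $K$ in $E$. Lemma 2 therefore gives
$$\det N=\sqrt{H_\lambda H_\mu^d}\,\sum_\xi\tilde p_\xi(T)\,\tilde p_{J\xi}(W),$$
where $\xi$ runs over an orthonormal basis of $K$.

The group $S_d$ acts orthogonally on $K$ by permuting the $d$ blocks. Under $\xi\mapsto\tilde p_\xi$, this action permutes $T_1,\dots,T_d$. Moreover, $K$ is the highest weight space of weight $\lambda$ in
$$(A^{\otimes n}\otimes E_\mu^{\otimes d})^{(S_m)^d}=(\mathbb S_\mu A)^{\otimes d},$$
where $S_d$ permutes the factors. By Schur–Weyl duality, $S^\nu$ occurs in $K$ with multiplicity $a$.

The element $\sum_\pi\chi^\nu(\pi)\pi$ acts as $H_\nu$ times the orthogonal projection onto the $S^\nu$-isotypic component. Choosing a basis of $K$ adapted to that component gives
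$$\Psi=\sqrt{H_\lambda H_\mu^d}\;H_\nu\sum_{l=1}^{f^\nu a}F_l(T)G_l(W),$$
with both families orthonormal. Hence
$$(\Psi,\Psi)=H_\lambda H_\mu^dH_\nu^2f^\nu\cdot a.$$
Since $\Psi$ is a linear combination of $d!$ determinants, Proposition 5(a) and (b) prove part 1.

### Inner partition of size two

Let $\lambda\vdash2n$ and $\nu\vdash n$, and put $a=\langle s_\nu[s_{(2)}],s_\lambda\rangle$. Take $T\in A\otimes A\otimes V$ and $W\in A'\otimes A'\otimes V$. The matrix
$$Y=\sum_{p,q}z_{pq}\,(T_p+T_p^{\mathsf T})\otimes(W_q-W_q^{\mathsf T})$$
is skew-symmetric. Let $Y_\lambda$ be its principal submatrix on the cells of $\lambda$, and define
$$\Theta=\Delta_\nu(\partial/\partial Z)\operatorname{Pf}Y_\lambda .$$

By the definition of the Pfaffian, $2^nn!\operatorname{Pf}Y_\lambda=\langle\omega_\lambda,Y^{\otimes n}\rangle$. Put $T_p^+=(T_p+T_p^{\mathsf T})/2$ and $W_q^-=(W_q-W_q^{\mathsf T})/2$. By (2) and Lemma 2,
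$$\Theta=2^n\big\langle\omega_\lambda\otimes\delta_\nu,\,(T^+)^{\otimes n}\otimes(W^-)^{\otimes n}\big\rangle=\frac{2^n\sqrt{H_\lambda}}{f^\nu}\sum_\xi p_\xi(T^+)\,p_{J\xi}(W^-).$$
Here $J=J_\lambda\otimes1$, and $\xi$ runs over an orthonormal basis of $E=E_\lambda\otimes E_\nu\subset(A\otimes A\otimes V)^{\otimes n}$.

The tensor $(T^+)^{\otimes n}$ is invariant under $S_2\wr S_n$, so only the space $K=E^{S_2\wr S_n}$ contributes. This is the highest weight space of weight $(\lambda,\nu)$ in
$$\operatorname{Sym}^n(\operatorname{Sym}^2A\otimes V)=\bigoplus_\kappa\mathbb S_\kappa(\operatorname{Sym}^2A)\otimes\mathbb S_\kappa V.$$
Hence $\dim K=a$.

Let $\xi\in K$. Permutations of the $n$ pairs are even in $S_{2n}$, so $J\xi$ is $S_n$-invariant. A transposition within a pair is odd, so it negates $J\xi$. Consequently $p_\xi(T^+)=p_\xi(T)$ and $p_{J\xi}(W^-)=p_{J\xi}(W)$. Lemma 1 now gives
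$$(\Theta,\Theta)=4^nH_\lambda H_\nu^2\cdot a .$$
Pfaffians are computable in polynomial time, so $\Theta$ can be evaluated by the interpolation used for Theorem B. Proposition 5(a) and (b) prove part 2. The equality of the two coefficients in part 2 is the standard conjugation identity for plethysm. ∎

## 7. Long rows and long columns

Suppose that $\nu$ has Durfee size at most $k$, that is, $\nu_{k+1}\le k$. Such partitions include all hooks. A twisted determinant decides positivity for them up to moving boundedly many boxes.

**Theorem D.** *There is a randomized algorithm, running in time $n^{O(k^2)}$ on triples with $\nu_{k+1}\le k$, with the following properties.*

- *If $g(\lambda,\mu,\nu)>0$, it accepts with probability at least $1/2$.*
- *If $g(\lambda,\mu,\kappa)=0$ for every $\kappa\vdash n$ with at most $k^2$ cells outside $\nu$, it always rejects.*

*Proof.* Let $\alpha=(\nu_1,\dots,\nu_k)\vdash a$ and $\gamma=(\nu_{k+1},\nu_{k+2},\dots)\vdash b$. Put $\beta=\gamma'$, so that $\ell(\beta)\le k$.

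Take $T,W,Z$ as in Theorem A, with indices $p,q\le\ell(\alpha)$. Take further variables $\widehat T_p\in A\otimes B'$, $\widehat W_q\in A'\otimes B$ and $\widehat Z=(\hat z_{pq})$, with indices $p,q\le\ell(\beta)$. Define
$$\widehat M_{(i,j),(i',j')}=\sum_{p,q}z_{pq}T_p(i,i')W_q(j,j')+\sum_{p,q}\hat z_{pq}\widehat T_p(i,j')\widehat W_q(j,i'),$$
$$\widehat\Phi=\Delta_\alpha(\partial/\partial Z)\,\Delta_\beta(\partial/\partial\widehat Z)\,\det\widehat M .$$

Let $X$ and $\widehat X$ be the two sums, viewed as elements of $(A\otimes A')\otimes(B\otimes B')$. The tensor $\omega_\lambda\otimes\omega_\mu$ is $S_n$-invariant. So the part of $\det\widehat M$ of bidegree $(a,b)$ in $(Z,\widehat Z)$ is
$$\frac1{a!\,b!}\big\langle\omega_\lambda\otimes\omega_\mu,\;X^{\otimes a}\otimes\widehat X^{\otimes b}\big\rangle.$$
Put $\Omega=\omega_\lambda\otimes\omega_\mu\otimes\delta_\alpha\otimes\delta_\beta$. By (2),
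$$\widehat\Phi=\big\langle\Omega,\;T^{\otimes a}\otimes W^{\otimes a}\otimes\widehat T^{\otimes b}\otimes\widehat W^{\otimes b}\big\rangle.$$

The group $S_a\times S_a\times S_b\times S_b$ permutes the tensor positions paired with $T$, $W$, $\widehat T$ and $\widehat W$ respectively. The elements $(\sigma,\sigma,\tau,\tau)$ fix $\Omega$. By Lemma 1,
$$(\widehat\Phi,\widehat\Phi)=a!\,b!\sum_{\sigma\in S_a,\ \tau\in S_b}\langle\Omega,(\sigma,1,\tau,1)\Omega\rangle .$$

The element $(\sigma,1,\tau,1)$ acts by $\sigma\tau\otimes1$ on $\omega_\lambda$, by $\sigma\otimes\tau$ on $\omega_\mu$, by $\sigma\otimes 1$ on $\delta_\alpha$, and by $\tau\otimes 1$ on $\delta_\beta$. By Lemma 2, the summand equals
$$H_\lambda\chi^\lambda(\sigma\tau)\cdot H_\mu\operatorname{sgn}(\tau)\chi^\mu(\sigma\tau^{-1})\cdot\frac{\chi^\alpha(\sigma)\,\chi^\beta(\tau)}{(f^\alpha f^\beta)^2}.$$
Since $\sigma$ and $\tau$ have disjoint supports, $\sigma\tau^{-1}$ is conjugate to $\sigma\tau$. Also $\operatorname{sgn}\cdot\chi^\beta=\chi^\gamma$. Frobenius reciprocity now gives
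$$(\widehat\Phi,\widehat\Phi)=H_\lambda H_\mu H_\alpha^2H_\beta^2\sum_\kappa c^\kappa_{\alpha\gamma}\,g(\lambda,\mu,\kappa),$$
where the $c^\kappa_{\alpha\gamma}$ are Littlewood–Richardson coefficients. Interpolation in at most $2k^2$ variables evaluates $\widehat\Phi$. Proposition 5(b) then tests whether this sum is positive.

Since $\nu=\alpha\cup\gamma$, we have $c^\nu_{\alpha\gamma}=1$, which gives the first property. If $c^\kappa_{\alpha\gamma}>0$, Weyl's inequalities $\kappa_{i+j-1}\le\alpha_i+\gamma_j$ give $\kappa_i\le\nu_i+k$ for $i\le k$, and $\kappa_{k+j}\le\gamma_j=\nu_{k+j}$ for $j\ge1$. So $\kappa$ has at most $k^2$ cells outside $\nu$, which gives the second property. ∎
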